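\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\C}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cl}{cl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the rationality of the moduli space of cubic fivefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of cubic hypersurfaces in $\PP^6$ is rational.
The proof goes through a canonical form: a general cubic in seven variables is,
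in an essentially unique way, a weighted sum of the cubes of sixteen
self-associated points. We then show that the moduli space of unordered
self-associated sets in affine $n$-space is rational for every $n$. It also
follows that $\mc M_8\times\PP^6$ and $\mc M_{10}\times\PP^{17}$ are rational.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a complex vector space of dimension $n$. The quotient
$\Sym^dV/GL(V)$ is, birationally, the moduli space of hypersurfaces of degree
$d$ in $\PP^{n-1}$. Whether it is rational is a classical problem of invariant
theory (see \cite{D}, \cite{B}). The answer is known to be positive for binary
forms (\cite{BK}), for plane curves of all but finitely many degrees
(\cite{SB}, \cite{Ka}, \cite{BB}, \cite{BBK}), and for cubic surfaces, where it
can be read off from Sylvester's pentahedral form. We are not aware of an
earlier positive answer for hypersurfaces whose degree and dimension are both at
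least 3.

We consider cubics, and write $\mc C_n=\Sym^3V/GL(V)$. The moduli space
$\mc C_7$ of cubic fivefolds has dimension 35. It is stably rational for a
standard reason: the group $SL(7)$ is special and acts generically freely on
cubic forms. To get rationality, we replace Sylvester's pentahedron by the
following object.

\begin{definition}
Let $N=2n+2$. A {\it weighted self-associated (s.a.) set} $\Gamma$ in $V$
consists of points $v_1,\dots,v_N\in V$, not contained in an affine hyperplane,
and weights $\lambda_1,\dots,\lambda_N\in\C^*$, such that
\begin{equation}\label{eq_sa}
\sum\lambda_i=0,\qquad \sum\lambda_iv_i=0,\qquad \sum\lambda_iv_i^2=0 .
\end{equation}
\end{definition}

For general $\Gamma$, the points form a self-associated set in $\PP^n\supset V$
in the sense of Castelnuovo and Coble (\cite{DO}, \cite{EP}), and they determine
the weights up to a common factor.

\begin{example}
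For distinct numbers $t_1,\dots,t_N$, take $v_i=(t_i,t_i^2,\dots,t_i^n)$ and
$\lambda_i=\prod_{j\ne i}(t_i-t_j)^{-1}$. Then \eqref{eq_sa} follows from
Lagrange interpolation.
\end{example}

\begin{example}\label{ex_main}
Let $n=7$. Take the fourteen points
$$(z^8,z^2,z^4,z^{13},z^5,z^3,z^7),\qquad z^{14}=1,$$
with weight $1/14$, and the two points $(0,0,0,0,0,0,\pm1)$ with weight $-1/2$.
This is a weighted s.a. set (see the Appendix). We call it $\Gamma_0$.
\end{example}

Let $\mc B_n$ be the moduli space of weighted s.a. sets up to reordering, affine
transformations and rescaling of the weights. Sending $\Gamma$ to the cubic
$\sum\lambda_iv_i^3$ defines a map $\sigma$ from weighted s.a. sets to cubic
forms. The numbers of moduli on the two sides are
$$
\begin{array}{c|ccccc}
n&4&5&6&7&8\\ \hline
\dim\mc B_n&14&20&27&35&44\\
\dim\mc C_n&4&10&20&35&56
\end{array}
$$

The map $\sigma$ is related to the smoothing of Gorenstein algebras with Hilbert
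function $(1,n,n,1)$: if the cubic $\sigma(\Gamma)$ is not a cone, then its
apolar algebra is a degeneration of the coordinate ring of $\Gamma$. For $n=5$,
Ranestad-Schreyer (\cite{RS}) lifted the general such algebra to the spinor
tenfold. For $n=6$, the general one is not smoothable (\cite{EI}, \cite{J1}), so
$\sigma$ is not dominant in spite of the table. For $n=7$, a computer
calculation gave the following.

\begin{theorem}[Bertone-Cioffi-Roggero, \cite{BCR}]\label{thm_bcr}
Every graded Gorenstein algebra with Hilbert function $(1,7,7,1)$ is smoothable.
\end{theorem}

We will show that $\sigma$ induces a birational map from $\mc B_7$ to $\mc C_7$
(Theorem \ref{thm_form}), and that $\mc B_n$ is rational for every $n$ (Theorem
\ref{thm_B}). Together these give our main result, Corollary \ref{cor_main}:
\smallskip

\centerline{\it The moduli space of cubic fivefolds is rational.}
\smallskip

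\noindent The proof uses neither a computer nor Theorem \ref{thm_bcr}, which it
recovers.
\bigskip

The closest earlier work on moduli of s.a. sets concerns projective space. The
moduli space of {\it ordered} s.a. sets in $\PP^n$ is rational (\cite{DO};
\cite{EP}, cor. 8.4), and Eisenbud-Popescu asked about the unordered space
$\mc A_n$. R\'ios Ortiz (\cite{RO2}) proved that $\mc A_n\times\PP^{(n+1)(n+2)}$
is rational if $4\nmid n+1$, and deduced the rationality of
$\mc M_8\times\PP^{56}$ and $\mc M_{10}\times\PP^{99}$. For even $n$, Theorem
\ref{thm_B} lowers these three exponents to $n$, $6$ and $17$ (Corollary
\ref{cor_even}).

\subsubsection*{Notation and conventions.}

The ground field is $\C$. Let $S=\bigoplus S_k$ be the ring of polynomial
functions on $V$. We identify $\Sym^kV$ with the dual of $S_k$, so that $v^k$ is
evaluation at $v$. A quotient $X/G$ means any variety with function field
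$\C(X)^G$. If a dominant rational map $X\dashrightarrow Z$ of irreducible
varieties has, on a dense invariant open set, the $G$-orbits as its fibers, then
$\C(Z)=\C(X)^G$ (\cite{PV}, sec. 2).

\section{Cubic forms and weighted s.a. sets}

\subsection{The canonical form in seven variables}\label{sec_form}\

\bigskip

We begin with the usual description of s.a. sets by Lagrangian subspaces (cf.
\cite{EP}, sec. 8). Let $\mc X_n$ be the variety of ordered weighted s.a. sets in
$V=\C^n$. By definition,
$$\mc B_n=\mc X_n/\mc G,\qquad \mc G=\Aff(V)\times\C^*\times\mathfrak S_N .$$
Give $\C^N$ its standard quadratic form. Consider the bases $(w_0,\dots,w_n)$ of
Lagrangian subspaces of $\C^N$ such that no coordinate of $w_0$ vanishes. The
formulas
\begin{equation}\label{eq_frame}
\lambda_i=w_{0i}^2,\qquad v_i=(w_{1i},\dots,w_{ni})/w_{0i}
\end{equation}
identify $\mc X_n$ with the set of such bases modulo sign changes of the $N$
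coordinates. The Lagrangians form two irreducible families of dimension
$\binom{n+1}2$, and a single sign change exchanges the families. Hence $\mc X_n$
is irreducible of dimension $\binom{n+1}2+(n+1)^2$. The group
$\Aff(V)\times\C^*$ acts freely on it, so
$$\dim\mc B_n=n(n+3)/2 .$$

For $\Gamma\in\mc X_n$, put $F_k(\Gamma)=\sum\lambda_iv_i^k$. The substitutions
\begin{equation}\label{eq_H}
(v_i,\lambda_i)\longmapsto(tv_i+u,\ t^{-3}\lambda_i),\qquad t\in\C^*,\ u\in V,
\end{equation}
form a group $H$ of dimension $n+1$. By \eqref{eq_sa}, such a substitution leaves
$\sigma(\Gamma)=F_3$ unchanged and replaces $F_4$ by $tF_4+4uF_3$.

\begin{theorem}\label{thm_form}
Let $\dim V=7$. A general cubic $F\in\Sym^3V$ can be written as
$$F=\lambda_1v_1^3+\dots+\lambda_{16}v_{16}^3$$
with $v_i\in V$ and $\lambda_i\in\C$ satisfying \eqref{eq_sa}. The expression is
unique up to the order of the terms and the substitutions \eqref{eq_H}.
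Moreover, $\sigma$ induces a birational map $\mc B_7\dashrightarrow\mc C_7$.
\end{theorem}

Uniqueness will come from the products of pairs of quadrics apolar to $F$, and
existence from a dimension count. Petrakiev (\cite{P}), following Mukai, used
products of quadrics and a dimension count to lift twelve points in $\PP^5$ to
the spinor tenfold. The control of deformations by the square of the apolar
ideal goes back to Emsalem-Iarrobino (\cite{EI}). For related uniqueness
theorems one dimension higher, see \cite{RO1}.
\bigskip

{\it Proof of Theorem \ref{thm_form}.} We have
$$\dim\mc X_7-\dim H=92-8=84=\dim\Sym^3V .$$
So the main point is to show that a general fiber of
$\sigma:\mc X_7\to\Sym^3V$ is a single orbit of $H\times\mathfrak S_{16}$.

Call a cubic $F$ {\it nondegenerate} if $F(\ell S_2)\neq0$ for every nonzero
$\ell\in S_1$. In this case, the space of apolar quadrics
$$\fq=\{Q\in S_2:\ F(QS_1)=0\}$$
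has dimension $28-7=21$. For $k\ge4$, put
$$P_k(F)=\{G\in\Sym^kV:\ G(QQ'S_{k-4})=0\ \text{ for all }Q,Q'\in\fq\}.$$
Call a linear functional $\varphi:S\to\C$ an {\it extension} of $F$ if it
vanishes on $S_{\le2}$, restricts to $F$ on $S_3$, and for each $Q\in\fq$ there
are $\ell_Q\in S_1$ and $c_Q\in\C$ with
\begin{equation}\label{eq_ext}
\varphi(Qf)=\varphi(\ell_Qf)+c_Q\,\varphi(f)\qquad\text{for all }f\in S .
\end{equation}
For example, the functional $\varphi_0$ that equals $F$ on $S_3$ and is zero in
all other degrees is an extension, with $\ell_Q=0$ and $c_Q=0$. Taking $f\in\fq$
in \eqref{eq_ext} shows that the restriction of any extension to $S_4$ lies in
$P_4(F)$.

\begin{lemma}\label{lem_ext}
Suppose that $F=\sum_{i=1}^{16}\lambda_iv_i^3$ is nondegenerate and that
\eqref{eq_sa} holds. Then $\varphi(f)=\sum\lambda_if(v_i)$ is an extension of
$F$.
\end{lemma}

\begin{proof}
Let $K=\{f\in S:\varphi(fS)=0\}$. This ideal contains the ideal of the points,
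so $\dim S/K\le16$. The bilinear form $\varphi(fg)$ is nondegenerate on $S/K$.

The space $S_{\le1}$ injects into $S/K$. Indeed, if $\ell+c\in K$, then pairing
with $S_2$ gives $\ell=0$, and pairing with $S_3$ then gives $c=0$. The image is
isotropic of dimension 8, so it is its own orthogonal complement. Any $Q\in\fq$
is orthogonal to $S_{\le1}$. Therefore $Q$ is congruent modulo $K$ to an element
of $S_{\le1}$, which is \eqref{eq_ext}.
\end{proof}

\begin{lemma}\label{lem_unique}
Let $F$ be nondegenerate with $P_5(F)=0$. Two extensions of $F$ that agree on
$S_4$ are equal.
\end{lemma}

\begin{proof}
Let $\varphi,\varphi'$ be the extensions, and put $\delta=\varphi-\varphi'$. For
$f\in S_2$, equation \eqref{eq_ext} reads $\varphi(Qf)=F(\ell_Qf)$. As $F$ is
nondegenerate, this gives $\ell_Q=\ell'_Q$. For $f\in S_3$ we then get
$$\delta(Qf)=(c_Q-c_Q')F(f).$$
The right side vanishes for $f\in\fq S_1$. Thus $\delta|_{S_5}$ lies in $P_5(F)$,
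so it is zero. Choosing $f$ with $F(f)\ne0$, we find $c_Q=c'_Q$.

Consequently $\delta(Qf)=\delta((\ell_Q+c_Q)f)$ for all $f\in S$. The hypothesis
$P_5(F)=0$ also implies $\fq S_{k-2}=S_k$ for $k\ge5$. By induction on $k$,
$\delta$ vanishes on every $S_k$.
\end{proof}

Let $\Gamma\in\mc X_7$, and suppose that $F=\sigma(\Gamma)$ is nondegenerate.
Lemma \ref{lem_ext}, applied to the translates of $\Gamma$, shows that
\begin{equation}\label{eq_incl}
\C F_4(\Gamma)+V\cdot F\subseteq P_4(F).
\end{equation}

\begin{lemma}\label{lem_open}
For $\Gamma$ in a dense open subset $\mc X^\circ\subset\mc X_7$, the sixteen
points are distinct, the cubic $F=\sigma(\Gamma)$ is nondegenerate, and
$$P_4(F)=\C F_4(\Gamma)\oplus V\cdot F,\qquad P_5(F)=0 .$$
\end{lemma}

\begin{proof}
Over the open set of nondegenerate cubics, the spaces $\fq$ form a vector
bundle. Hence the conditions $\dim P_4(F)\le8$, $P_5(F)=0$ and
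$F_4(\Gamma)\notin V\cdot F$ are open. In the Appendix we check them, together
with nondegeneracy, for the sixteen distinct points of Example \ref{ex_main}.
Since $\dim V\cdot F=7$, the inclusion \eqref{eq_incl} is then an equality.
\end{proof}

Now fix $\Gamma\in\mc X^\circ$, with cubic $F$ and functional $\varphi$. Let
$\Gamma'=(v_i',\lambda_i')$ be any other expression of $F$ as in the theorem,
with functional $\varphi'$. By Lemmas \ref{lem_ext} and \ref{lem_open},
$$F_4(\Gamma')=tF_4(\Gamma)+4uF$$
for some $t\in\C$ and $u\in V$. Translating $\Gamma'$ by $-u$, we may assume that
$u=0$.

Suppose that $t=0$. Then $\varphi'=\varphi_0$ by Lemma \ref{lem_unique}. But a
linear combination of evaluations that vanishes on $S_{\ge4}$ is a multiple of
evaluation at the origin. This gives $F=0$, a contradiction.

So $t\ne0$, and after a substitution \eqref{eq_H} we may assume that $t=1$. Then
$\varphi'=\varphi$ by Lemma \ref{lem_unique}. Evaluations at distinct points are
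linearly independent, and $\varphi$ involves sixteen of them. Hence $\Gamma'$ is
a reordering of $\Gamma$.

In particular, the fibers of $\sigma$ through points of $\mc X^\circ$ have
dimension 8. By the count above, $\sigma(\mc X^\circ)$ contains a dense open
subset of $\Sym^3V$. This proves existence and uniqueness, and shows that
$$\C(\Sym^3V)=\C(\mc X_7)^{H\times\mathfrak S_{16}} .$$
Finally, $\sigma$ is $GL(V)$-equivariant, and the subgroups $GL(V)$, $H$,
$\mathfrak S_{16}$ generate $\mc G$. Taking $GL(V)$-invariants gives
$\C(\mc C_7)=\C(\mc B_7)$. \hfill$\Box$

\bigskip

\subsubsection*{Interpretation by Gorenstein algebras}\

\bigskip

Let $\Gamma\in\mc X^\circ$. Since $\varphi$ vanishes on $S_{\le2}$, the leading
form of any polynomial vanishing on $\Gamma$ is apolar to $F$. The ideal of
leading forms and the apolar ideal both have colength 16, so they are equal.
Therefore:
\smallskip

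{\it A general graded Gorenstein algebra with Hilbert function $(1,7,7,1)$ is
the flat limit of $t\Gamma$ as $t\to0$, for a set $\Gamma$ of sixteen distinct
points.}
\smallskip

These algebras form an irreducible family, so Theorem \ref{thm_bcr} follows. An
example in \cite{J2} asserts that the general such algebra is not a limit of
this kind, because $\dim\mc A_7=28$ is less than 35. That count omits the seven
parameters of the hyperplane at infinity.

\subsection{Rationality of $\mc B_n$}\

\bigskip

Let $\lambda\in(\C^*)^N$ have distinct entries with sum zero. Denote by
$M_\lambda$ the space $\C^N$ with the bilinear form
$\la f,g\ra=\sum\lambda_if_ig_i$. The vector $e=(1,\dots,1)$ is isotropic. If
$\Gamma$ has weights $\lambda$, then the values of affine-linear functions at its
points form a Lagrangian subspace $W_\Gamma\subset M_\lambda$ containing $e$. This
subspace determines $\Gamma$ up to $\Aff(V)$, and every Lagrangian containing $e$
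occurs.

Define operators $T_\lambda$ and $Y_\lambda$ on $M_\lambda$ by
$$(T_\lambda f)_i=\lambda_if_i,\qquad
(Y_\lambda f)_i=\sum_{j\ne i}\frac{\lambda_j}{\lambda_i-\lambda_j}f_j .$$
The first is self-adjoint and the second is skew-adjoint. They satisfy
\begin{equation}\label{eq_cm}
T+[T,Y]=e\,\la e,\cdot\,\ra ,
\end{equation}
since both sides have $(i,j)$ entry $\lambda_j$. This is a variant of the rank one
commutator equation of the Calogero-Moser system (\cite{KKS}). The feature we
need is that, for general $Y$, it can be solved uniquely for $T$.

\begin{theorem}\label{thm_B}
The variety $\mc B_n$ is rational for every $n\ge1$.
\end{theorem}

Combining this with Theorem \ref{thm_form}, we obtain:

\begin{cor}\label{cor_main}
The moduli space of cubic fivefolds is rational. That is, the field
$\C(\Sym^3\C^7)^{GL(7)}$ is purely transcendental over $\C$.
\end{cor}

{\it Proof of Theorem \ref{thm_B}.} Let $Z$ be the variety of pairs $(\beta,A)$,
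where $\beta\in(\C^*)^{2n}$ and $A$ is an $n\times n$ matrix such that
\begin{equation}\label{eq_Z}
A^t\diag(\beta_{n+1},\dots,\beta_{2n})\,A=-\diag(\beta_1,\dots,\beta_n).
\end{equation}
To give a point of $Z$, first choose $\beta_{n+1},\dots,\beta_{2n}$. Then choose
the columns of $A$ one at a time, each non-isotropic and orthogonal to the
earlier ones. This determines $\beta_1,\dots,\beta_n$. (Orthogonal bases are used
in the same way for ordered s.a. sets in \cite{EP}, cor. 8.4.) At each step we
pass to a dense open subset of a vector bundle. So $Z$ is irreducible and
rational, and
$$\dim Z=n+\bigl(n+(n-1)+\dots+1\bigr)=n(n+3)/2=\dim\mc B_n .$$
It is therefore enough to construct a rational map
$\psi:\mc X_n\dashrightarrow Z$ whose fibers, on a dense invariant open set, are
the $\mc G$-orbits. For this we need an orthogonal basis of $e^\perp/e$ that does
not depend on the order of the points. It will come from the vectors
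$Y_\lambda^ke$.

By a {\it triple} $(M,Y,e)$ we mean an $N$-dimensional space with a
nondegenerate symmetric form, a skew-adjoint operator and an isotropic vector.
Put $m_k=\la e,Y^{2k}e\ra$, so that $m_0=0$, and set $m_k=0$ if $k$ is not an
integer. Then
\begin{equation}\label{eq_gram}
\la Y^ie,Y^je\ra=(-1)^im_{(i+j)/2}.
\end{equation}
Let $d_k$ be the Gram determinant of $e,Ye,\dots,Y^{k-1}e$. From \eqref{eq_gram},
\begin{equation}\label{eq_d}
d_3=m_1^3,\qquad
d_{k+1}=(-1)^km_kd_k+(\text{a polynomial in }m_1,\dots,m_{k-1}).
\end{equation}
Call the triple {\it regular} if
\begin{enumerate}
\item[(a)] the map $T\mapsto T+[T,Y]$ is bijective on self-adjoint operators;
\item[(b)] $m_2$ and $d_3,\dots,d_N$ are nonzero.
\end{enumerate}
Call $\lambda$ regular if $(M_\lambda,Y_\lambda,e)$ is regular. This is an open
condition on $\lambda$.

\begin{lemma}\label{lem_regular}
Regular weights $\lambda$ exist.
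\end{lemma}

\begin{proof}
Up to isometry there is only one $M$, and the pairs $(Y,e)$ on it form an
irreducible variety. Conditions (a) and (b) are open. On the locus where (a)
holds, so is the condition
\begin{enumerate}
\item[(c)] the solution $T$ of \eqref{eq_cm} has $N$ distinct nonzero
eigenvalues.
\end{enumerate}

First we find a triple satisfying (b). Choose $m_1,m_2\neq0$. By \eqref{eq_d}, we
can choose $m_3,\dots,m_{N-1}$ successively so that $d_4,\dots,d_N\neq0$. On a
space with basis $f_0,\dots,f_{N-1}$, define a form and an operator by
$$\la f_i,f_j\ra=(-1)^im_{(i+j)/2},\qquad
\la f_i,Yf_j\ra=(-1)^im_{(i+j+1)/2}.$$
The first matrix is symmetric and invertible, and the second is skew-symmetric.
Comparing them, we see that $Yf_j=f_{j+1}$ for $j\le N-2$. So (b) holds with
$e=f_0$.

Next we find a triple satisfying (a) and (c). Let $M$ be the orthogonal sum of
$n+1$ hyperbolic planes, with isotropic bases $u_j,u_{-j}$ and
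$\la u_j,u_{-j}\ra=1$ for $1\le j\le n+1$. Choose distinct nonzero numbers
$c_1,\dots,c_{n+1}$ with sum zero. Then $e=\sum_{j>0}(u_j+c_ju_{-j})$ is
isotropic; write it as $\sum e_ju_j$. For small $\epsilon\ne0$, let
$Yu_j=(j/\epsilon)u_j$ for all $j$. The map in (a) multiplies the operator
$u_j\la u_k,\cdot\,\ra$ by $1-(j+k)/\epsilon\neq0$. So (a) holds, and
$$T=\sum_{j,k}\frac{\epsilon\,e_je_k}{\epsilon-j-k}\,u_j\la u_k,\cdot\,\ra
=T_0+\epsilon T_1+O(\epsilon^2).$$
Here $T_0$ is the scalar $c_j$ on the $j$-th plane. The diagonal block of $T_1$
on that plane is
$$u_j\mapsto\frac{c_j^2}{2j}\,u_{-j},\qquad u_{-j}\mapsto-\frac1{2j}\,u_j .$$
By first order perturbation of a semisimple eigenvalue, the eigenvalues of $T$
are $c_j\pm\sqrt{-1}\,\epsilon c_j/(2j)+o(\epsilon)$. They are distinct and
nonzero for small $\epsilon$.

By irreducibility, some triple satisfies (a), (b) and (c). Let $\lambda_i$ be the
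eigenvalues of its operator $T$. The eigenlines are mutually orthogonal, hence
non-isotropic. For an eigenvector $x$ with eigenvalue $\lambda_i$, equation
\eqref{eq_cm} gives
$$\lambda_i\la x,x\ra=\la e,x\ra^2 .$$
Thus the component $x_i$ of $e$ on the $i$-th eigenline is nonzero, and taking
$x=x_i$ gives $\la x_i,x_i\ra=\lambda_i$. In particular
$\sum\lambda_i=\la e,e\ra=0$. For $i\ne j$, equation \eqref{eq_cm} gives
$(\lambda_i-\lambda_j)\la x_i,Yx_j\ra=\lambda_i\lambda_j$, while
$\la x_i,Yx_i\ra=0$. So in the basis $x_1,\dots,x_N$ our triple is
$(M_\lambda,Y_\lambda,e)$.
\end{proof}

\begin{lemma}\label{lem_moments}
Regular weights $\lambda$ are determined, up to order, by $m_1,\dots,m_{N-1}$.
\end{lemma}

\begin{proof}
Since $d_N\ne0$, the vectors $e,Ye,\dots,Y^{N-1}e$ form a basis. By
\eqref{eq_gram}, the given numbers determine both $\la Y^ie,Y^je\ra$ and
$\la Y^ie,Y^{j+1}e\ra$ for $0\le i,j\le N-1$. Hence they determine the triple up
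to isomorphism. By (a) and \eqref{eq_cm}, the triple determines $T_\lambda$,
whose eigenvalues are the $\lambda_i$.
\end{proof}

We can now define $\psi$. Let $\lambda$ be regular and write $Y=Y_\lambda$. The
plane $\Pi$ spanned by $e$ and $Y^2e$ is nondegenerate, because $m_1\ne0$, and it
is orthogonal to $Ye$. Put $g_1=Ye$. For $2\le j\le2n$, let $g_j$ be the component
of $Y^{j+1}e$ orthogonal to the span of $e,Ye,\dots,Y^je$; this span is
nondegenerate by (b). Then $g_1,\dots,g_{2n}$ is an orthogonal basis of
$\Pi^\perp$, with
\begin{equation}\label{eq_norms}
\la g_1,g_1\ra=-m_1,\qquad \la g_j,g_j\ra=d_{j+2}/d_{j+1}\quad(j\ge2).
\end{equation}
Set $\beta_j=\la g_j,g_j\ra/m_2$.

Let $\Gamma$ have weights $\lambda$. Since
$e\in W_\Gamma\subset e^\perp=\C e\oplus\Pi^\perp$, we have
$W_\Gamma=\C e\oplus W'$ for a Lagrangian $W'\subset\Pi^\perp$. Suppose that $W'$
is transversal to the span of $g_{n+1},\dots,g_{2n}$. Then it has a unique basis
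of the form
$$g_j+\sum_{i=1}^nA_{ij}\,g_{n+i},\qquad j=1,\dots,n,$$
and the isotropy of $W'$ is equation \eqref{eq_Z}. Transversal Lagrangians exist,
since \eqref{eq_Z} has diagonal solutions. So $\psi(\Gamma)=(\beta,A)$ is defined
on a nonempty open subset of the irreducible variety $\mc X_n$.

This open set and the map $\psi$ are $\mc G$-invariant. Affine transformations
change neither $\lambda$ nor $W_\Gamma$. A permutation of the points induces an
isometry that respects $e$, $Y$ and $W_\Gamma$. Rescaling $\lambda$ multiplies the
form and all the $m_k$ by the same constant, and does not change $Y$, the $g_j$ or
$W_\Gamma$.

Conversely, suppose that $\psi(\Gamma)=\psi(\Gamma')$. Rescale both sets of
weights so that $m_2=1$. By \eqref{eq_norms} and \eqref{eq_d}, the numbers
$\beta_1,\dots,\beta_{2n}$ successively determine $m_1,m_3,m_4,\dots,m_{N-1}$. By
Lemma \ref{lem_moments}, we may reorder $\Gamma'$ so that the two sets have the
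same weights. They then have the same basis $g_j$ and the same matrix $A$. Hence
$W_\Gamma=W_{\Gamma'}$, and the two sets differ by an affine transformation.

So the fibers of $\psi$ are the $\mc G$-orbits. Since $\dim Z=\dim\mc B_n$, the
map $\psi$ is dominant, and $\C(\mc B_n)=\C(Z)$. \hfill$\Box$

\begin{remark}
The maps $\sigma$ and $\psi$ are defined over ${\bf Q}$, and $Z$ is rational over
${\bf Q}$. Birationality can be checked after extending the ground field. So
Corollary \ref{cor_main} holds over every field of characteristic zero.
\end{remark}

\subsection{The case of even $n$}\

\bigskip

We use three results of R\'ios Ortiz. Let $L$ be one family of Lagrangians in
$\C^N$ with its standard form, and let $R$ be the group of signed permutation
matrices of determinant 1. For $n\ge2$, the moduli space $\mc A_n$ of unordered
s.a. sets in $\PP^n$ is birational to $L/R$ (\cite{RO2}, lemma 4.2). Further,
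$\mc A_6$ is birational to $\mc M_8$, and $\mc A_8$ is birational to
$\mc M_{10}\times\PP^9$ (\cite{RO1}, thms. A and C).

\begin{cor}\label{cor_even}
For even $n\ge2$, the variety $\mc A_n\times\PP^n$ is rational. In particular,
$\mc M_8\times\PP^6$ and $\mc M_{10}\times\PP^{17}$ are rational.
\end{cor}

\begin{proof}
Let $\mc W$ be the tautological bundle on $L$, and $\PP(\mc W)$ its bundle of
lines. Modulo $\Aff(V)\times\C^*$, a basis as in \eqref{eq_frame} amounts to a
Lagrangian together with the line $\C w_0$ in it. Hence $\mc B_n$ is birational
to $\PP(\mc W)/R$.

The finite group $R/\{\pm1\}$ acts faithfully, and so generically freely, on $L$.
Since $\mc W$ has odd rank $n+1$, the element $-1$ acts trivially on
$\mc W\otimes\det\mc W$. This bundle therefore descends to a vector bundle on a
dense open subset of $L/R$. Thus $\mc B_n$ is birational to
$\mc A_n\times\PP^n$, and Theorem \ref{thm_B} applies.
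\end{proof}

\begin{remark}
The operator $Y_\lambda$ depends on the hyperplane at infinity. For this reason
the argument does not decide whether $\mc A_n$ itself, or $\mc M_8$, is rational.
\end{remark}

\subsection*{APPENDIX: The computation for $\Gamma_0$}\

\bigskip

Denote the coordinates in Example \ref{ex_main} by $a,b,c,p,q,r,s$. Grade $S$ by
${\bf Z}/14$, giving these variables the {\it classes}
$$8,\ 2,\ 4,\ 13,\ 5,\ 3,\ 7 .$$
We write $\cl(\mu)$ for the class of a monomial $\mu$. The 28 quadratic monomials
are distributed as follows.
$$
\begin{array}{c|l}
\text{class}&\text{left table}\\ \hline
0&s^2\\
2&a^2,\ pr\\
4&b^2,\ pq\\
8&c^2,\ qr\\
3&cp\\
13&aq\\
5&br
\end{array}
\qquad\qquad
\begin{array}{c|l}
\text{class}&\text{right table}\\ \hline
7&ap,\ bq,\ cr\\
6&bc,\ ps,\ r^2\\
12&ac,\ qs,\ p^2\\
10&ab,\ rs,\ q^2\\
1&as,\ bp\\
9&bs,\ cq\\
11&cs,\ ar
\end{array}
$$
The functional of $\Gamma_0$ takes the value 1 on monomials of class 0 that are
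not powers of $s$, and vanishes on all other monomials, including $1=s^0$. So
\eqref{eq_sa} holds. The points span $V$ affinely, because $1$ and the seven
variables have distinct classes. The cubic $F=\sigma(\Gamma_0)$ equals 1 on
$$abc,\quad aps,\quad bqs,\quad crs,\quad bp^2,\quad cq^2,\quad ar^2,$$
and vanishes on the other cubic monomials.

The classes in the right table are the negatives of the classes of the
variables. It follows that $F$ is nondegenerate, and that $\fq$ is spanned by the
ten monomials of the left table and the differences of monomials of equal class
in the right table. Thus each $P_k(F)$ is the direct sum of its parts
$P_k(F)_d$, consisting of functionals supported on monomials of class $d$. The
permutation $(a\,b\,c)(p\,q\,r)$ preserves $F$ and multiplies classes by 9. Its
orbits on classes are
$$\{0\},\quad\{7\},\quad\{8,2,4\},\quad\{13,5,3\},\quad\{6,12,10\},\quad
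\{1,9,11\}.$$

\subsubsection*{Degree four}
Let $G\in P_4(F)_d$. For $i+j=d$, denote by $[i,j]$ the matrix of values
$G(\mu\nu)$, where $\mu$ and $\nu$ run through the quadratic monomials of classes
$i$ and $j$, in the order listed. Every quartic monomial of class $d$ occurs in
one of these matrices. Since $G$ vanishes on products of two elements of $\fq$:
\begin{itemize}
\item if $i$ and $j$ are both on the left, then $[i,j]=0$;
\item if $i$ is on the left and $j$ on the right, then each row of $[i,j]$ is
constant;
\item if both are on the right, then the difference of any two rows is constant.
\end{itemize}
In the six cases below, a quartic monomial stands for the value of $G$ on it.
\medskip

{\it Class $0$.} We have $s^4=0$. The matrices $[8,6]$, $[2,12]$, $[4,10]$ give
\begin{align*}
bc^3&=c^2ps=c^2r^2,& bcqr&=pqrs=qr^3,\\
a^3c&=a^2qs=a^2p^2,& acpr&=pqrs=p^3r,\\
ab^3&=b^2rs=b^2q^2,& abpq&=pqrs=pq^3 .
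\end{align*}
The matrices $[3,11]$, $[13,1]$, $[5,9]$ give $c^2ps=acpr$, $a^2qs=abpq$ and
$b^2rs=bcqr$. There are no new monomials in $[7,7]$. So $G$ is determined by
$pqrs$.
\medskip

{\it Class $7$.} The matrices $[2,5]$, $[4,3]$, $[8,13]$ vanish. Then $[6,1]$,
$[12,9]$, $[10,11]$ give
\begin{align*}
abcs&=aps^2-bp^2s=ar^2s,\\
abcs&=bqs^2-cq^2s=bp^2s,\\
abcs&=crs^2-ar^2s=cq^2s .
\end{align*}
There are no new monomials in $[0,7]$. So $G$ is determined by $abcs$.
\medskip

{\it Class $8$.} Assume that $abqs=0$. The matrices $[0,8]$, $[4,4]$, $[3,5]$
vanish. From $[13,9]$ we get $acq^2=0$, and from $[2,6]$,
$$a^2bc=a^2ps=a^2r^2,\qquad 0=bcpr=p^2rs=pr^3 .$$
Hence
$$[12,10]=\begin{pmatrix}a^2bc&acrs&0\\0&0&q^3s\\abp^2&0&0\end{pmatrix}.$$
Comparing the last row with the second, and then with the first, shows that this
matrix is zero. There are no new monomials in $[7,1]$ and $[11,11]$. So $G=0$.
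\medskip

{\it Class $13$.} Assume that $abcp=0$. The matrices $[0,13]$ and $[8,5]$ vanish.
From $[3,10]$ we get $cprs=cpq^2=0$. The second rows of $[2,11]$ and $[4,9]$ then
give $apr^2=bpqs=0$. Hence
$$[6,7]=\begin{pmatrix}0&b^2cq&0\\ap^2s&0&0\\0&0&cr^3\end{pmatrix},\qquad
[12,1]=\begin{pmatrix}a^2cs&0\\0&0\\ap^2s&bp^3\end{pmatrix}.$$
Comparing rows, the first matrix is zero, and then so is the second. The first
rows of $[2,11]$ and $[4,9]$ now give $a^3r=b^3s=0$. So $G=0$.
\medskip

{\it Class $6$.} The matrices $[2,4]$ and $[3,3]$ vanish. In particular,
$$c^2p^2=p^2qr=a^2pq=b^2pr=0 .$$
Each row of $[8,12]$, $[13,7]$, $[5,1]$ contains one of these monomials, so these
matrices vanish. The only remaining entry of $[9,11]$ is $bcs^2$, which must be
zero. Hence $[0,6]=0$. The only remaining entry of $[10,10]$ is $q^4$, which must
also be zero. So $G=0$.
\medskip

{\it Class $1$.} The matrix $[2,13]$ vanishes, so $apqr=0$. This kills the second
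rows of $[8,7]$ and $[4,11]$, so $bq^2r=cpqs=0$. These kill $[5,10]$ and $[3,12]$,
so $ab^2r=ac^2p=0$. These in turn kill the first rows of $[4,11]$ and $[8,7]$. The
only remaining entry of $[6,9]$ is $bps^2$, which must be zero. Hence $[0,1]=0$,
and $G=0$.
\medskip

By symmetry, $P_4(F)_d$ has dimension at most one for $d$ in
$$\Sigma=\{0,2,3,4,5,7,8,13\},$$
and is zero otherwise. Thus $\dim P_4(F)\le8$. For a variable $x$, let $x^*\in V$
be the dual basis vector. By \eqref{eq_incl}, the nonzero quartic $x^*F$ spans the
part of class $\cl(x)$. The quartic $F_4(\Gamma_0)$ has class 0 and takes the
value 1 on $pqrs$. So it spans the remaining part, and does not lie in
$V\cdot F$.

\subsubsection*{Degree five}
Suppose that $0\ne D\in P_5(F)_d$. For a variable $x$, the functional
$D_x(f)=D(xf)$ lies in $P_4(F)_{d-\cl(x)}$. At least one $D_x$ is nonzero, and so
is a nonzero multiple of one of the eight generators above. For each of these
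generators, all seven variables occur among the monomials on which it is
nonzero. Therefore $D_y\ne0$, and $d-\cl(y)\in\Sigma$, for every variable $y$.

Taking $y=b,r,c,q$, we see that $d-2,\ d-3,\ d-4,\ d-5$ lie in $\Sigma$. The only
four consecutive residues in $\Sigma$ are $2,3,4,5$, so $d=7$. Then $D_a$ is a
nonzero multiple of $p^*F$, which gives $D(abp^3)\ne0$. But $D_b$ is a multiple of
$q^*F$, which vanishes on $ap^3$. This contradiction shows that $P_5(F)=0$.

\begin{thebibliography}{99}

\bibitem{BCR} C. Bertone, F. Cioffi, M. Roggero, {\it Smoothable Gorenstein
points via marked schemes and double-generic initial ideals}, Exp. Math. 31
(2022); arXiv:1712.06392.

\bibitem{BK} F. Bogomolov, P. Katsylo, {\it Rationality of some quotient
varieties}, Mat. Sb. 126 (1985).

\bibitem{B} C. B\"ohning, {\it The rationality problem in invariant theory},
arXiv:0904.0899.

\bibitem{BB} C. B\"ohning, H.-C. Graf von Bothmer, {\it Rationality of the moduli
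spaces of plane curves of sufficiently large degree}, Invent. Math. 179 (2010).

\bibitem{BBK} C. B\"ohning, H.-C. Graf von Bothmer, J. Kr\"oker, {\it Rationality
of moduli spaces of plane curves of small degree}, arXiv:0904.0890.

\bibitem{D} I. Dolgachev, {\it Rationality of fields of invariants}, Proc.
Sympos. Pure Math. 46, part 2 (1987).

\bibitem{DO} I. Dolgachev, D. Ortland, {\it Point sets in projective spaces and
theta functions}, Ast\'erisque 165 (1988).

\bibitem{EP} D. Eisenbud, S. Popescu, {\it The projective geometry of the Gale
transform}, J. Algebra 230 (2000).

\bibitem{EI} J. Emsalem, A. Iarrobino, {\it Some zero-dimensional generic
singularities; finite algebras having small tangent space}, Compositio Math. 36
(1978).

\bibitem{J1} J. Jelisiejew, {\it VSPs of cubic fourfolds and the Gorenstein locus
of the Hilbert scheme of 14 points on ${\bf A}^6$}, Linear Algebra Appl. 557
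(2018).

\bibitem{J2} J. Jelisiejew, {\it Hilbert schemes of points and applications},
thesis, arXiv:2205.10584.

\bibitem{Ka} P. Katsylo, {\it Rationality of the moduli variety of curves of
genus 3}, Comment. Math. Helv. 71 (1996).

\bibitem{KKS} D. Kazhdan, B. Kostant, S. Sternberg, {\it Hamiltonian group
actions and dynamical systems of Calogero type}, Comm. Pure Appl. Math. 31
(1978).

\bibitem{P} I. Petrakiev, {\it On self-associated sets of points in small
projective spaces}, Comm. Algebra 37 (2009); arXiv:math/0604518.

\bibitem{PV} V. Popov, E. Vinberg, {\it Invariant theory}, Algebraic Geometry IV,
Encyclopaedia Math. Sci. 55, Springer, 1994.

\bibitem{RS} K. Ranestad, F.-O. Schreyer, {\it Varieties of sums of powers}, J.
Reine Angew. Math. 525 (2000).

\bibitem{RO1} \'A. D. R\'ios Ortiz, {\it Canonical curves from self-associated
points}, arXiv:2612.13979.

\bibitem{RO2} \'A. D. R\'ios Ortiz, {\it The moduli of curves is stably rational
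for $g\le10$}, arXiv:2612.18104.

\bibitem{SB} N. Shepherd-Barron, {\it The rationality of some moduli spaces of
plane curves}, Compositio Math. 67 (1988).

\end{thebibliography}

\end{document}
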